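# Hilbert's Tenth Problem over the p-adic Integers is in PSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that one can decide in polynomial space whether a system of polynomial equations with integer coefficients has a solution in the $p$-adic integers. The prime $p$ is given in binary, and the polynomials may be given by arithmetic circuits. The same holds for deciding whether a projective variety has a $\mathbb Q_p$-point. To our knowledge, all earlier bounds were at least doubly exponential in the number of variables. We also reduce from doubly to singly exponential the precision at which solvability of congruences guarantees a $p$-adic solution.

## 1. Introduction

### Previous results

Solvability of polynomial systems over $\mathbb R$ has been known to be in PSPACE since Canny [Ca88]. Solvability over $\mathbb C$ [AGS26] and over $\mathbb R$ [Me26, OA26] has recently been placed in the counting hierarchy CH. Much less is known for the non-archimedean completions of $\mathbb Q$.

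Solvability over $\mathbb Z_p$ is NP-hard, and it is decidable [Ne63, Co69]. By Greenberg's theorem [Gr66] it suffices to solve the system modulo a large enough power $p^M$, and Birch and McCann [BM67] made $M$ effective. The best bound we know is due to Chistov and Karpinski [CK97]. For $n$ variables, degree $d$ and coefficients of $h$ bits, they give an integer $\Delta$ with
$$\log\Delta\le h\,d^{\,2^{n(1+o(1))}}$$
such that $M=v_p(\Delta)+1$ suffices for every $p$. Exhaustive search modulo $p^M$ then takes triply exponential time.

The gap with the real case is pointed out in [AIRR12, §1.1], which contrasts PSPACE over $\mathbb R$ with the quadruply exponential $p$-adic bound obtained from [BM67].

There are two separate obstacles. The known precision $M$ is doubly exponential. Even when $M$ is singly exponential, guessing a solution modulo $p^M$ gives only NEXP. We remove both obstacles.

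### New results

Input polynomials are given by division-free arithmetic circuits with binary integer constants. This includes the dense and sparse encodings. The prime $p$ and the exponent $M$ are given in binary.

**Theorem 1.** *Given $p$ and $f_1,\dots,f_m\in\mathbb Z[x_1,\dots,x_n]$, each of the following questions can be decided in PSPACE.*

1. *Do the $f_i$ have a common zero in $\mathbb Z_p^n$?*
2. *For homogeneous $f_i$, do they have a nonzero common zero in $\mathbb Q_p^n$?*
3. *Given also $M$, do they have a common zero modulo $p^M$?*

**Theorem 2.** *Let $n,d\ge2$ and $h\ge1$. Suppose that the $f_i$ have degree at most $d$ and coefficients of at most $h$ bits. There is a positive integer $\Delta$ with*
$$\log\Delta\le h\,d^{\,n^{O(1)}}$$
*such that, for every prime $p$, the system $f=0$ is solvable in $\mathbb Z_p$ if and only if it is solvable modulo $p^{v_p(\Delta)+1}$.*

**Theorem 3.** *From $(f,p,M)$ and an index $\sigma$ of polynomial length, one can compute in polynomial space a nonzero polynomial $q_\sigma\in\mathbb Z[T]$ of singly exponential degree and bit size. If $f\equiv0\pmod{p^M}$ is solvable, then it has a solution in $\mathbb Z_p^n$ each of whose coordinates is a root of some $q_\sigma$.*

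All three theorems are unconditional and assume nothing about smoothness or dimension. We do not settle affine solvability over $\mathbb Q_p$ with unbounded denominators. If a bound $v_p(x_i)\ge-k$ is supplied with $k$ in binary, Theorem 1 applies after rescaling.

### Method

The family in Theorem 3 resembles Koiran's notion of an *algebraic number generator* [Ko10]. He proposes as a hitting set the roots of exponentially many univariate polynomials of exponential size. Such a set stays manageable because individual coefficient bits can be computed in a small complexity class, and because high-powered constants such as $2^{2^i}$ have short descriptions. Koiran assumes the hitting property and deduces a lower bound for the permanent.

We use the same kind of object to obtain an algorithm. Theorem 3 constructs an input-dependent generator, with PSPACE in place of his CH/poly, and proves that it hits the solution set. Its points are defined by equations
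$$\text{(an iterated derivative of exponential order)}=u\,p^{e},$$
where $u$, $e$ and the orders of differentiation have polynomially many bits.

Two geometric arguments make this work.

- In Section 3 we run Greenberg's induction with a Hilbert function as the measure of progress, in place of dimension. This keeps degrees bounded throughout.
- In Section 4 we locate solutions by derivatives, an idea found in Cohen's decision procedure [Co69] and in deflation methods [Le02]. A finite determinacy property shows that the orders grow only by a factor $O(n^2)$ per variable.

## 2. Standard tools

Write $R=\mathbb Q[x_1,\dots,x_n]$ and $v=v_p$. For an ideal $I$, let $I_{\le k}$ be its subspace of polynomials of degree at most $k$, and put $H_I(k)=\dim R_{\le k}/I_{\le k}$. We write $V(I)$ for the complex zero set. For a finite set $F$ of polynomials, put $v(F(a))=\min_{P\in F}v(P(a))$. The *bit size* of a polynomial is the largest bit length of a coefficient.

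**Hensel's lemma.** Let $g_1,\dots,g_c\in\mathbb Z_p[x]$ and let $J$ be a $c\times c$ Jacobian minor. If $a\in\mathbb Z_p^n$ and $v(g(a))>2v(J(a))$, then $g$ has a zero $a'\in\mathbb Z_p^n$ with $v(a'-a)\ge v(g(a))-v(J(a))$.

**Chardin's bound** [Ch89]. If $\mathfrak q\subset R$ is a prime of dimension $r$ and degree $\delta$, then $H_{\mathfrak q}(k)\le\delta\binom{k+r}{r}$.

**Effective elimination.** Let $F\subset\mathbb Z[x]$ be finite, of degree at most $D$ and bit size at most $h$, where $D\ge n\ge2$.

- **(E1)** The ideal $(F)\subset R$ has at most $D^n$ minimal primes. Each such prime $\mathfrak p$ has degree at most $D^n$, and $\mathfrak p_{\le D^n}$ has zero set $V(\mathfrak p)$ [He83].
- **(E2)** Suppose $G\in\mathbb Z[x]$ has degree at most $D$ and bit size at most $h$, and vanishes on $V(F)$. Then $bG^s\in F\,\mathbb Z[x]$ for positive integers $b,s$ with $s\le D^{n^{O(1)}}$ and $\log b\le hD^{n^{O(1)}}$. This is the arithmetic Nullstellensatz [KPS01, Theorem 1], applied to $1-yG$ and a maximal linearly independent subset of $F$.
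- **(E3)** If $\mathfrak p$ is a minimal prime of $(F)$, then $\mathfrak p_{\le k}$ has a $\mathbb Q$-basis of integer polynomials of bit size at most $h(kD)^{n^{O(1)}}$.

We derive (E3). Let $\mathrm{Ch}(u_0,\dots,u_r)$ be the primitive integer Chow form of $\mathfrak p$, where $r=\dim\mathfrak p$. By the arithmetic Bézout inequality [KPS01, §2.2], its bit size is at most $hD^{O(n)}$.

Over the algebraic closure of $\mathbb Q(u_1,\dots,u_r)$, the form $\mathrm{Ch}$ is a scalar times a product of distinct linear forms $u_0\cdot(1,\xi)$, where each $\xi$ is a generic point of $V(\mathfrak p)$. At a generic zero of such a factor, $\nabla_{u_0}\mathrm{Ch}$ is a nonzero multiple of $(1,\xi)$. Let $P^{\rm hom}$ be the homogenization in degree $k$ of $P\in R_{\le k}$. It follows that $P\in\mathfrak p$ if and only if
$$P^{\rm hom}(\nabla_{u_0}\mathrm{Ch})=A\cdot\mathrm{Ch}$$
for some polynomial $A$. This is a linear system of size $(kD)^{n^{O(1)}}$ in the coefficients of $P$ and $A$. Cramer's rule gives (E3).

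**Space.** Integer arithmetic is in uniform NC. So are iterated products, determinants and characteristic polynomials of matrices over $\mathbb Z$ or $\mathbb Z[s]$ [BCP83, Be84]. These operations therefore need only polylogarithmic space.

Consider polynomially many consecutive stages built from such operations, with all intermediate data of length $2^{\mathrm{poly}(N)}$. The final output can be computed in space $\mathrm{poly}(N)$, by letting each stage recompute the bits of the preceding one when it needs them.

## 3. Proof of Theorem 2

We may assume that some $f_i$ is nonzero.

### 3.1 Smooth charts of low degree

The first lemma compares upper and lower bounds for Hilbert functions, in the manner of Chardin and Philippon [CP99].

**Lemma 4.** *Let $\mathfrak q$ be a prime of codimension $c\ge1$ that is minimal over an ideal generated in degree at most $e$. Then $\mathfrak q_{\le n^2e}$ contains $c$ polynomials with a $c\times c$ Jacobian minor outside $\mathfrak q$.*

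*Proof.* Put $k=n^2e$, $r=n-c$ and $\delta=\deg\mathfrak q$. By the Jacobian criterion in characteristic zero, it suffices to show that $\mathfrak q_{\le k}$ spans $\mathfrak qR_{\mathfrak q}/\mathfrak q^2R_{\mathfrak q}$ over the residue field.

Suppose that its image lies in a hyperplane. The preimage of this hyperplane in $R$ is a $\mathfrak q$-primary ideal $\mathfrak a$. It satisfies $\mathfrak a_{\le k}=\mathfrak q_{\le k}$, and $R_{\mathfrak q}/\mathfrak aR_{\mathfrak q}$ has length two.

Take general linear combinations $u_1,\dots,u_c$ of the given generators, so that $\mathfrak q$ is minimal over $(u)$. They lie in $\mathfrak a$. After a general linear change of coordinates, the residue field of $\mathfrak q$ has degree $\delta$ over $\Bbbk=\mathbb Q(x_1,\dots,x_r)$. Call the other coordinates $y_1,\dots,y_c$. The algebra $B=R_{\mathfrak q}/(u)$ is a finite-dimensional quotient of $\Bbbk[y]$.

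We claim that $B$ is spanned over $\Bbbk$ by monomials in $y$ of degree at most $ce$. Write
$$u_i(y)-u_i(z)=\sum_j b_{ij}(y,z)(y_j-z_j),\qquad \deg b_{ij}<e,$$
and let $\beta=\det(b_{ij})$. By Cramer's rule, $y_j\beta=z_j\beta$ in $B\otimes_\Bbbk B$. Hence
$$\mathfrak b=\{(\mathrm{id}\otimes\ell)(\beta):\ell\in\mathrm{Hom}_\Bbbk(B,\Bbbk)\}$$
is an ideal of $B$. Its elements are represented in degree at most $ce$.

Extend scalars to $\bar\Bbbk$, and let $\xi$ be a point of $B$. Then $\beta(\xi,z)$ is the determinant of a matrix expressing the regular sequence $u(z)$ in terms of $z-\xi$. Such a determinant is nonzero in the local algebra at $\xi$ [BH98, Corollary 2.3.10]. So $\mathfrak b$ vanishes at no point of $B$. Therefore $\mathfrak b=B$, which proves the claim.

Thus $R_{\mathfrak q}/\mathfrak aR_{\mathfrak q}$ has a $\Bbbk$-basis of $2\delta$ monomials in $y$ of degree at most $ce$. Multiplying them by monomials in $x_1,\dots,x_r$ gives
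$$H_{\mathfrak q}(k)=H_{\mathfrak a}(k)\ge2\delta\binom{k-ce+r}{r}\ge2\delta\Big(1-\frac{rce}{k}\Big)\binom{k+r}{r}.$$
Since $rc\le n^2/4$, this contradicts Chardin's bound. ∎

Put
$$d_*=n^{3n}d,\qquad E=(2nd_*)^2.$$

**Lemma 5.** *Let $\mathfrak p$ be any prime containing $f_1,\dots,f_m$. There are a prime $\mathfrak q$ with $(f)\subseteq\mathfrak q\subseteq\mathfrak p$, polynomials $g_1,\dots,g_c\in\mathfrak q$ with $c=\operatorname{codim}\mathfrak q$, and a $c\times c$ Jacobian minor $J$ of $g$, such that $J\notin\mathfrak p$. The $g_i$ and $J$ have degree at most $d_*$.*

*Proof.* For $0\le i\le n$, let $d_i=n^{3i}d$ and let $I_i$ be the ideal generated by $\mathfrak p_{\le d_i}$. Let $c_i$ be the least codimension of a prime between $I_i$ and $\mathfrak p$. Since $1\le c_0\le\dots\le c_n\le n$, we have $c_i=c_{i+1}$ for some $i<n$.

Choose a prime $\mathfrak q$ of this codimension with $I_{i+1}\subseteq\mathfrak q\subseteq\mathfrak p$. It is minimal over $I_i$. Lemma 4 gives $g$ of degree at most $n^2d_i$ and a minor $J\notin\mathfrak q$ of degree at most $d_{i+1}$. As $\mathfrak p_{\le d_{i+1}}\subseteq\mathfrak q$, it follows that $J\notin\mathfrak p$. ∎

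The $g_j$ can be chosen from any given basis of $\mathfrak q_{\le n^2d_i}$. We take them from the integer basis supplied by (E3).

**Lemma 6.** *Let $\mathfrak p$ be prime, and let $J\notin\mathfrak p$ have degree at most $d_*$. If an ideal $I$ contains $\mathfrak p_{\le E}$ and $J$, then $H_I(E)\le H_{\mathfrak p}(E)/\sqrt E$.*

*Proof.* Write $H=H_{\mathfrak p}$. Multiplication by $J$ is injective modulo $\mathfrak p$, so
$$H_I(E)\le H(E)-H(E-d_*).$$

Fix a degree-compatible monomial order. Let $S_k$ be the set of standard monomials of degree at most $k$, homogenized to degree $k$ with a variable $x_0$. Then $|S_k|=H(k)$. Dividing a member of $S_k$ by one of its variables gives a member of $S_{k-1}$. Therefore
$$kH(k)=\sum_{\mu\in S_k}\sum_{i=0}^n\deg_{x_i}\mu\le\sum_{\mu\in S_{k-1}}\sum_{i=0}^n(1+\deg_{x_i}\mu)=(k+n)H(k-1).$$
Thus $H(k-1)\ge(1-n/k)H(k)$. Iterating gives $H(E-d_*)\ge(1-2nd_*/E)H(E)$, and $2nd_*/E=1/\sqrt E$. ∎

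### 3.2 A shallow tree

We build a tree whose nodes are alternately finite systems of integer polynomials and prime ideals.

- The root is $\{f_1,\dots,f_m\}$.
- The children of a system $F$ are the minimal primes of $(F)$.
- At a prime $\mathfrak p$, fix $\mathfrak q,g,J$ as in Lemma 5. The only child of $\mathfrak p$ is the system $F_{\mathfrak p}$ consisting of $J$ and a basis of $\mathfrak p_{\le E}$.

Every system has degree at most $E$, and every prime contains the $f_i$. Each prime satisfies $1\le H_{\mathfrak p}(E)\le E^{2n}$. By Lemma 6, a branch therefore contains at most $4n+1$ primes.

For a prime node $\mathfrak p$, let $B_{\mathfrak p}\subset\mathfrak p$ consist of $g$, the chosen basis of $\mathfrak p_{\le E}$, and a basis of $\mathfrak p_{\le E^n}$. All bases come from (E3). By (E1), the zero set of $B_{\mathfrak p}$ is $V(\mathfrak p)$.

Working up from the leaves, we define positive integers $\Delta_F$ and $\Delta_{\mathfrak p}$, independent of $p$, with the following property.

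> If $a\in\mathbb Z_p^n$ satisfies $v(F(a))>v(\Delta_F)$, or $v(B_{\mathfrak p}(a))>v(\Delta_{\mathfrak p})$, then $f$ has a zero in $\mathbb Z_p^n$.

**System nodes.** For each child $\mathfrak p$ of $F$, list $B_{\mathfrak p}$ as $P_{\mathfrak p,0},P_{\mathfrak p,1},\dots$, and expand
$$\prod_{\mathfrak p}\Big(\sum_kP_{\mathfrak p,k}(x)\,y^k\Big)=\sum_lG_l(x)\,y^l.$$
Every $G_l$ vanishes on $V(F)$. By (E2) there are $b,s$ with $bG_l^s\in F\,\mathbb Z[x]$ for all $l$: take the product of the individual constants and the largest exponent. Put
$$\Delta_F=b\prod_{\mathfrak p}\Delta_{\mathfrak p}^{\,s}.$$
By Gauss's lemma,
$$v(b)+s\sum_{\mathfrak p}v(B_{\mathfrak p}(a))=v(b)+s\min_lv(G_l(a))\ge v(F(a)).$$
So $v(F(a))>v(\Delta_F)$ implies $v(B_{\mathfrak p}(a))>v(\Delta_{\mathfrak p})$ for some child. If $F$ has no children, the same inequality shows that the hypothesis never holds.

**Prime nodes.** The prime $\mathfrak q$ is minimal over $(g)$. For each other minimal prime $\mathfrak r$ of $(g)$, let $B_{\mathfrak r}$ be a basis of $\mathfrak r_{\le E^n}$ from (E3). A point of $V(\mathfrak p)\cap V(\mathfrak r)$ lies on two components of $V(g)$, so $J$ vanishes there. By (E2) there are $b,s$ such that
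$$bJ^s\in(B_{\mathfrak p}\cup B_{\mathfrak r})\,\mathbb Z[x]\qquad\text{for all }\mathfrak r.\tag{1}$$
Put $\Delta_{\mathfrak p}=b\,\Delta_{F_{\mathfrak p}}^{s+2}$ and $t=v(\Delta_{F_{\mathfrak p}})$. Suppose that $v(B_{\mathfrak p}(a))>v(b)+(s+2)t$.

If $v(J(a))>t$, then $v(F_{\mathfrak p}(a))>t$ and we are done by induction.

Otherwise, Hensel's lemma gives $a'\in\mathbb Z_p^n$ with $g(a')=0$ and $v(a'-a)>v(b)+(s+1)t$. Then $v(J(a'))\le t$, and
$$v(B_{\mathfrak p}(a'))>v(b)+st\ge v(bJ(a')^s).$$
By (1), $a'$ is not a zero of any $\mathfrak r$. It is therefore a zero of $\mathfrak q$, and hence of $f$.

**Sizes.** All degrees, branching numbers, exponents $s$, and numbers of polynomials $G_l$ are at most $E^{n^{O(1)}}$. By (E3), each level of the tree multiplies bit sizes by at most $E^{n^{O(1)}}$. Since the depth is $O(n)$, all bit sizes and all $\log b$ are at most $hE^{n^{O(1)}}$.

Going up one level multiplies the largest $\log\Delta$ by at most $E^{n^{O(1)}}$ and adds $\log b$. At the root we obtain $\log\Delta\le hE^{n^{O(1)}}=h\,d^{\,n^{O(1)}}$. This proves Theorem 2. ∎

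## 4. Solutions with short descriptions

### 4.1 Frames

Put $D_i^0=\partial/\partial x_i$. Suppose that rational functions $\gamma_1,\dots,\gamma_{j-1}$ and derivations $D_i^{j-1}$ for $i\ge j$ have been defined. Set $\delta_j=D_j^{j-1}$. A *$j$-word* is an expression
$$\delta_j^{k_j}\cdots\delta_1^{k_1}\varphi,\qquad\varphi\in\{x_1,\dots,x_n,f_1,\dots,f_m\},$$
and its *length* is $k_1+\dots+k_j$. Choose a $j$-word $\gamma_j$ with $\delta_j\gamma_j\ne0$, and put
$$D_i^j=D_i^{j-1}-\frac{D_i^{j-1}\gamma_j}{\delta_j\gamma_j}\,\delta_j\qquad(i>j).$$
We call $(\gamma_1,\dots,\gamma_j)$ a *frame*.

Let $A_0=R$ and $A_j=A_{j-1}[1/\delta_j\gamma_j]$. All $j$-words lie in $A_{j-1}$. A point of $\mathbb Q_p^n$ is *regular* for the frame if evaluation at it extends to $A_j$.

At a regular point, $(\gamma_1,\dots,\gamma_j,x_{j+1},\dots,x_n)$ is a system of formal coordinates, and $D_i^j$ is the partial derivative with respect to $x_i$ in these coordinates. This follows by induction from the formal inverse function theorem.

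**Lemma 7.** *Suppose that every $\gamma_j$ has length less than $L$. Put $Q_0=1$ and $Q_j=Q_{j-1}^{2L+1}\delta_j\gamma_j$. Then*
$$Q_j,\qquad Q_{j-1}^{2L}\gamma_j,\qquad Q_{j-1}^{2L}\delta_j\gamma_j$$
*are integer polynomials. Their degrees and bit sizes are at most $S(2L)^{O(n)}$, where $S\ge n$ bounds the degrees and the logarithms of the $\ell_1$-norms of the $f_i$.*

*Proof.* Write $Q=Q_{j-1}$. Assume inductively that $QD$ has integer polynomial coefficients for every derivation $D$ among $\delta_1,\dots,\delta_j$ and the $D_i^{j-1}$. The identity
$$D\Big(\frac P{Q^s}\Big)=\frac{Q\cdot(QD)P-sP\cdot(QD)Q}{Q^{s+2}}\tag{2}$$
shows that $Q^{2L}\gamma_j$ and $N_i=Q^{2L}D_i^{j-1}\gamma_j$ are integer polynomials. The induction continues because
$$Q_j=QN_j,\qquad Q_jD_i^j=N_j\,QD_i^{j-1}-N_i\,Q\delta_j.$$

Let $S_{j-1}\ge S$ bound the degrees and logarithmic $\ell_1$-norms of $Q$ and of the coefficients of the $QD$. Each of the at most $L$ applications of (2) adds $O(S_{j-1}+\log L)$ to the degree and logarithmic norm of the numerator. Hence $S_j\le(2L)^{O(1)}S_{j-1}$. ∎

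### 4.2 The structure theorem

**Proposition 8.** *Let $M\ge1$ and $L=M(2n+4)^{2n}$. Suppose that $f\equiv0\pmod{p^M}$ is solvable. Then there are a frame $(\gamma_1,\dots,\gamma_n)$ of words of length less than $L$ and a regular point $a\in\mathbb Z_p^n$ such that*
$$f(a)\equiv0\pmod{p^M},\qquad\gamma_j(a)=u_jp^{e_j}\quad(1\le j\le n).$$
*Here $u_j,e_j$ are integers with $0\le u_j<p^{n+2}L^2$ and $|e_j|\le(2L+1)^n$.*

*Proof.* Call a power series over $\mathbb Q_p$ *integral* if its coefficients lie in $\mathbb Z_p$. Put
$$K_0=M,\qquad K_j=2(j+2)^2K_{j-1},$$
so that $K_n\le L$.

We construct the frame together with finite sets $\mathcal F_0\subseteq\dots\subseteq\mathcal F_n$ of rational functions, starting from
$$\mathcal F_0=\{x_1,\dots,x_n,\ f_1/p^M,\dots,f_m/p^M\}.$$
For $j\ge1$, the set $\mathcal F_j$ will contain a *pivot* $\pi_j=\delta_j\gamma_j/\nu_j$, where $\nu_j\in\mathbb Q_p^\times$.

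A point is *$j$-good* if it is regular for $(\gamma_1,\dots,\gamma_j)$, all members of $\mathcal F_j$ take values in $\mathbb Z_p$ there, and $\pi_1,\dots,\pi_j$ take unit values there.

A *$j$-map* at a $j$-good point $a$ is a tuple $\Phi\in\mathbb Q_p[[t]]^n$, in any finite number of variables $t$, such that

- $\Phi(0)=a$;
- $\gamma_1(\Phi),\dots,\gamma_j(\Phi)$ are constant;
- $\Phi_{j+1},\dots,\Phi_n$ are integral.

The last $n-j$ coordinates may be any integral series with the correct constant terms, and they determine $\Phi$.

We maintain three properties.

**(a$_j$)** Every member of $\mathcal F_j$ is presented as $\omega/\nu$, where $\omega$ is a $j$-word of length at most $K_j$ and $\nu\in\mathbb Q_p^\times$ satisfies $v(\nu)\le K_j$.

**(b$_j$)** There is a $j$-good point at which $\gamma_i=u_ip^{e_i}$ for all $i\le j$.

**(c$_j$)** *Finite determinacy.* Let $\Phi$ be a $j$-map at any $j$-good point. If $F(\Phi(t))$ is integral through total degree $K_j$ for every $F\in\mathcal F_j$, then $F(\Phi(p^{j+1}t))$ is integral for every $F\in\mathcal F_j$.

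For $j=0$, property (a) is clear and (b) is the hypothesis. For (c), note that $p^MF(\Phi)$ is integral. So replacing $t$ by $pt$ makes all terms of degree greater than $M$ integral.

Now assume the three properties for $j-1$. Write $\delta=\delta_j$, $K=K_{j-1}$ and $B=(j+2)K$. Let $a$ be the point given by (b$_{j-1}$).

**Step 1: choosing $\gamma_j$.** Let $r\ge0$ be the least integer such that
$$p^{rk}\,\delta^kF(a)/k!\in\mathbb Z_p\qquad\text{for all }F\in\mathcal F_{j-1},\ 0\le k\le K.\tag{3}$$
Put $\rho=p^{r+j}$ and $F_k=\rho^k\delta^kF/k!$.

Let $\Lambda(w)$ be the $(j-1)$-map at $a$ with $\Lambda_j=a_j+\rho w$ and $\Lambda_i=a_i$ for $i>j$. Taylor's formula gives
$$F_k(\Lambda(w))=\sum_{i\ge0}\binom{k+i}{i}F_{k+i}(a)\,w^i.\tag{4}$$
By (3), property (c$_{j-1}$) applies to $\Lambda(p^{-j}w)$. Hence $F_k(a)\in\mathbb Z_p$ for all $F\in\mathcal F_{j-1}$ and *all* $k\ge0$.

Condition (3) fails with $r-1$ in place of $r$. For $r=0$, this is seen by taking $F=x_j$ and $k=1$. So for some $W\in\mathcal F_{j-1}$, the valuations $b_k=v(W_k(a))\ge0$ satisfy $b_k<(j+1)k$ for some $k\le K$. Take the least such $k$, which is positive. Choose $\kappa\ge k$ minimizing $b_\kappa+\kappa$. Then
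$$\kappa+b_\kappa<B,\qquad b_{\kappa+i}\ge b_\kappa-i\quad(i\ge0),\qquad b_{\kappa-1}\ge b_\kappa-j.\tag{5}$$
The last inequality follows from the choice of $\kappa$ if $\kappa>k$, and from the minimality of $k$ if $\kappa=k$.

Write $W=\omega/\nu$ as in (a$_{j-1}$). Define
$$\gamma_j=\delta^{\kappa-1}\omega,\qquad\nu_j=\delta\gamma_j(a)\ne0,\qquad\pi_j=\frac{\delta\gamma_j}{\nu_j}=\frac{W_\kappa}{W_\kappa(a)},$$
and
$$\mathcal F_j=\{F_k:F\in\mathcal F_{j-1},\ 0\le k\le K\}\cup\{\pi_j\}.$$
The point $a$ is $j$-good. Since $\rho^\kappa\nu_j=\kappa!\,\nu\,W_\kappa(a)$, we have
$$v(\nu_j)\le v(\rho\nu_j)\le K+B\le K_j.\tag{6}$$
The normalizing constants of the $F_k$ with $k\le K$ have valuation at most $2K$. All word lengths are less than $K+B$. Thus (a$_j$) holds.

We will also use the function
$$G=\frac{\gamma_j}{\rho\nu_j}=\frac{W_{\kappa-1}}{\kappa\,W_\kappa(a)},\qquad\text{which satisfies }\rho\,\delta G=\pi_j.$$

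**Step 2: proof of (b$_j$).** By (4) and (5), every member of $\mathcal F_j$ is integral along $\Lambda(pw)$. The pivots have unit constant terms, so they become units of $\mathbb Z_p[[w]]$. Substitution of $\Lambda(pw)$ therefore maps $A_j$ into $\mathbb Z_p[[w]][1/p]$, and elements of this ring can be evaluated on $p\mathbb Z_p$.

It follows that $\Lambda(w)$ is a $j$-good point for every $w\in p^2\mathbb Z_p$. The values of $\gamma_1,\dots,\gamma_{j-1}$ at these points equal their values at $a$.

By (4) and (5) again,
$$G(\Lambda(w))=G(a)+w+\sum_{i\ge2}\theta_iw^i,$$
where $v(\theta_i)\ge1-i-v(\kappa)$ and $v(G(a))\ge-j-v(\kappa)$. Substituting $w=p^2\kappa z$ gives
$$G(a)+p^2\kappa\Big(z+\sum_{i\ge2}\theta'_iz^i\Big),\qquad v(\theta'_i)\ge i-1.$$
The expression in parentheses is the identity plus a contraction of $\mathbb Z_p$. It is therefore a bijection of $\mathbb Z_p$.

Put $e_j=v(\rho\nu_j)-j-v(\kappa)$. Then $\gamma_j(a)\in p^{e_j}\mathbb Z_p$, and on the points $\Lambda(w)$ above, $\gamma_j$ takes every value in
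$$\gamma_j(a)+p^{\,e_j+j+2+2v(\kappa)}\,\mathbb Z_p.$$
One of these values is $u_jp^{e_j}$ for an integer $u_j$ with $0\le u_j<p^{j+2}\kappa^2$. This proves (b$_j$).

**Step 3: proof of (c$_j$).** Let $\Phi(t)$ be a $j$-map at a $j$-good point $a'$, and suppose it satisfies the hypothesis of (c$_j$). The constants $\rho$, $\kappa$ and $W_\kappa(a)$ remain those of Step 1.

Let $y(t)$ be the truncation of $\Phi_j$ to degree at most $K_j$. It is integral because $x_j\in\mathcal F_j$. Let $\Psi(t,w)$ be the $(j-1)$-map at $a'$ with
$$\Psi_j=y(t)+\rho w,\qquad\Psi_i=\Phi_i\quad(i>j).$$
Then $\Psi(t,0)$ and $\Phi(t)$ agree through degree $K_j$. For $F\in\mathcal F_{j-1}$, the series
$$F(\Psi(t,w))=\sum_kF_k(\Psi(t,0))\,w^k$$
is integral through total degree $K$, because $F_k\in\mathcal F_j$ for $k\le K$. By (c$_{j-1}$), the series $F(\Psi(p^jt,p^jw))$ is integral. Applying $\partial_w^k/k!$ shows that
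$$p^{jk}F_k(\Psi(p^jt,p^jw))\quad\text{is integral for all }k.$$
Put $C=(j+1)B$. Together with (5), this gives
$$p^C\,U(\Psi(p^jt,p^jw))\quad\text{is integral for all }U\in\mathcal F_j\cup\{G\}.\tag{7}$$

Now put $\Theta(t,w)=\Psi(p^{j+1}t,p^jw)$. Through degree $K_j$, the series $U(\Theta(t,0))$ agrees with $U(\Phi(p^{j+1}t))$. By (7), its terms of higher degree are divisible by $p^{K_j-C}$. Consequently:

- $U(\Theta(t,0))$ is integral for all $U\in\mathcal F_j$;
- $\pi_j(\Theta(t,0))$ is a unit of $\mathbb Z_p[[t]]$;
- $G(\Theta(t,0))-G(a')\in p^{K_j-C}\mathbb Z_p[[t]]$, because $G(\Phi)$ is constant.

Let $C'=C+j$, and note that $2C'\le K_j$. The series $\Gamma=p^C\big(G(\Theta)-G(a')\big)$ is integral by (7). It satisfies
$$\Gamma(t,0)\in p^{2C'}\mathbb Z_p[[t]],\qquad\partial_w\Gamma(t,0)=p^{C'}\pi_j(\Theta(t,0)).$$
So $p^{-2C'}\Gamma(t,p^{C'}z)$ is integral, vanishes at the origin, and has a unit as its coefficient of $z$. The formal implicit function theorem over $\mathbb Z_p$ gives an integral series $z(t)$ with
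$$z(0)=0,\qquad\Gamma(t,p^{C'}z(t))=0.$$

Thus $\Theta(t,p^{C'}z(t))$ is a $j$-map at $a'$ with the same last $n-j$ coordinates as $\Phi(p^{j+1}t)$. The two maps are therefore equal. By (7), for every $U\in\mathcal F_j$,
$$U(\Phi(p^{j+1}t))-U(\Theta(t,0))\in p^{C'-C}\,\mathbb Z_p[[t]].$$
Since $U(\Theta(t,0))$ is integral, this proves (c$_j$).

**Step 4: conclusion.** Let $a$ now be the point given by (b$_n$). Since $\mathcal F_0\subseteq\mathcal F_n$, it lies in $\mathbb Z_p^n$ and solves the congruences. It remains to bound the exponents $e_j$.

By (6) and the definition of $e_j$, we have $v(\nu_j)-L\le e_j\le L$. The pivots are units at $a$, so $v(\delta_i\gamma_i(a))=v(\nu_i)\le L$ for all $i$. The definition of $Q_i$ then gives
$$v(Q_i(a))\le(2L+1)\,v(Q_{i-1}(a))+L,$$
and hence $2v(Q_i(a))\le(2L+1)^i-1$.

Finally, $Q_{j-1}^{2L}\delta_j\gamma_j$ is an integer polynomial, so $v(\nu_j)\ge-2L\,v(Q_{j-1}(a))$. These inequalities give $|e_j|\le(2L+1)^n$. ∎

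## 5. The algorithm

Let $N$ be the input length. Introduce a variable and an equation for each circuit gate. This preserves solvability over $\mathbb Z_p$ and modulo $p^M$. We may therefore assume that the $f_i$ have degree at most two and are written densely. In this section, "exponential" means at most $2^{\mathrm{poly}(N)}$.

### 5.1 Proof of Theorem 3

An index $\sigma$ encodes:

- the words $\gamma_1,\dots,\gamma_n$, with their orders of differentiation in binary;
- the integers $u_j,e_j$;
- a coordinate $i\in\{1,\dots,n\}$.

These data must obey the bounds of Proposition 8, so $\sigma$ has polynomial length. If $\sigma$ is malformed, or if some $\delta_j\gamma_j$ is identically zero, set $q_\sigma=1$.

**Computing the system.** Let $P_j$ be the polynomial
$$Q_{j-1}^{2L}\,(\gamma_j-u_jp^{e_j}),$$
multiplied by $p^{-e_j}$ if $e_j<0$. By Lemma 7, it is an integer polynomial whose dense encoding has exponential length.

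Formula (2) acts linearly on the numerator $P$. Once the data for $j-1$ are known, each numerator needed for $j$ is therefore an iterated product of exponentially many explicit matrices of exponential size, applied to a vector. There are $n$ such stages. By Section 2, the $P_j$ can be computed in polynomial space.

For the data supplied by Proposition 8, the point $a$ is a nonsingular zero of $(P_1,\dots,P_n)$. Indeed, $Q_{j-1}(a)\ne0$ and the $\gamma_j$ are formal coordinates at $a$.

**Eliminating variables.** We use the generalized characteristic polynomial [Ca90]. Choose an exponential bound $D>\max_j\deg P_j$, and consider
$$\mathbb Z[s][x]\big/\big(x_1^D-sP_1,\ \dots,\ x_n^D-sP_n\big).$$
The leading monomials $x_j^D$ are pairwise coprime. So this algebra is free over $\mathbb Z[s]$, with basis the monomials whose exponents are all less than $D$.

One reduction step is a linear operator on polynomials of $x$-degree at most $nD$. It lowers the degree of each reducible monomial, so its $nD$-th power computes normal forms. We can therefore compute in polynomial space the matrix of multiplication by $x_i$, and its characteristic polynomial $\chi(s,T)$. Define $q_\sigma(T)\ne0$ to be the leading coefficient of $\chi$ with respect to $s$.

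Let $a\in\mathbb Q_p^n$ be a nonsingular zero of $P$. By the implicit function theorem there is $x(\varepsilon)\in\mathbb Q_p[[\varepsilon]]^n$ with
$$x(0)=a,\qquad P_j(x(\varepsilon))=\varepsilon\,x_j(\varepsilon)^D\quad(1\le j\le n).$$
By Cayley–Hamilton, $\chi(1/\varepsilon,x_i(\varepsilon))=0$. Multiplying by $\varepsilon^{\deg_s\chi}$ and setting $\varepsilon=0$ gives $q_\sigma(a_i)=0$. With Proposition 8, this proves Theorem 3. ∎

### 5.2 Listing p-adic roots

We need the roots of $q_\sigma$ to exponentially many digits, so we cannot lift one digit at a time. Instead, each round halves the cluster of roots around the one we want. A similar halving, using signs of derivatives, selects real roots in [Me26].

**Lemma 9.** *Let $q\in\mathbb Z[T]$ be nonzero, of exponential size, and computable in polynomial space. From a string $\tau$ of polynomial length one can compute in polynomial space an integer $z_\tau\in[0,p^M)$, in such a way that every root of $q$ in $\mathbb Z_p$ is congruent modulo $p^M$ to some $z_\tau$.*

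*Proof.* We may assume that $D=\deg q\ge1$. Let $\beta_1,\dots,\beta_D\in\overline{\mathbb Q}_p$ be the roots, with multiplicity. Fix a root $\alpha\in\mathbb Z_p$, and put
$$S(r)=\{i:v(\beta_i-\alpha)\ge r\}.$$
We maintain a pair $(r,z)$ with $0\le z<p^r$ and $z\equiv\alpha\pmod{p^r}$. We start from $(0,0)$ and stop when $r\ge M$.

In one round, let $r'\in[r,M]$ be the largest integer with $|S(r')|>|S(r)|/2$, and let $s=|S(r')|$. The string $\tau$ supplies $r'$ and $s$. We will compute $\alpha$ modulo $p^{r'+1}$. Either this finishes the computation, or $|S(r'+1)|\le|S(r)|/2$. So there are at most $1+\log_2D$ rounds.

Put $\ell=3D^2$ and
$$\psi_r(y)=\frac{y^\ell-p^{r\ell-1}}{y^\ell-p^{r\ell-2}}.$$
If $y$ has degree at most $D^2$ over $\mathbb Q_p$, then either $v(y)\ge r$ or $v(y^\ell)\le r\ell-3$. In the first case $v(\psi_r(y))=1$, and in the second $v(\psi_r(y))=0$.

Define
$$w(T)=\psi_r(T-z)^D\prod_{k=1}^D\psi_{r'}(T-\beta_k)\in\mathbb Q(T).$$
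Then
$$v(w(\beta_i))=D\cdot\mathbf 1_{i\in S(r)}+\#\{k:v(\beta_i-\beta_k)\ge r'\}.$$
This integer equals $D+s$ if $i\in S(r')$, and is smaller otherwise. Indeed, if $i\in S(r)\setminus S(r')$, the indices $k$ being counted lie in $S(r)\setminus S(r')$, which has fewer than $s$ elements. If $i\notin S(r)$, the value is at most $D$.

Let $h_q$ be the bit size of $q$, so that $v(\beta_i)\ge-h_q$. Put
$$\eta(T)=\Big(1+\big(w(T)^2/p^{2(D+s)-1}\big)^{M+h_q}\Big)^{-1}.$$
At $\beta_i$, the inner quotient has valuation $1$ if $i\in S(r')$, and valuation at most $-1$ otherwise. So $\eta(\beta_i)-\mathbf 1_{i\in S(r')}$ has valuation at least $M+h_q$. The rational number
$$\mu=\sum_i\beta_i\,\eta(\beta_i)$$
therefore satisfies $v(\mu-s\alpha)\ge r'$. Hence there is an integer $u$ with $0\le u<ps$ such that
$$\frac{\mu+up^{r'}}{s}\equiv\alpha\pmod{p^{r'+1}}.$$
The string $\tau$ also supplies $u$. The new $z$ is the residue of the left side, and the new $r$ is $r'+1$.

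It remains to check the space bound. Let $A$ be the companion matrix of $q$. The product defining $w$ is a quotient of determinants of polynomials in $TI-A$, and $\mu=\operatorname{tr}(A\,\eta(A))$. All of these objects have exponential size.

To reduce a $p$-integral fraction modulo $p^{r'+1}$, first cancel powers of $p$ so that its denominator $b$ is prime to $p$. Find $b'<p$ with $bb'\equiv1\pmod p$ by search. Then $b'\sum_{i=0}^{r'}(1-bb')^i$ is an inverse of $b$ modulo $p^{r'+1}$.

Each round thus consists of a bounded number of polynomial-space stages, and there are polynomially many rounds. We output $z$ modulo $p^M$. On a string $\tau$ for which the procedure is undefined, we output $0$. ∎

### 5.3 Proof of Theorem 1

For question 3, enumerate all tuples $(\sigma_1,\tau_1,\dots,\sigma_n,\tau_n)$. For each tuple, let $z_i$ be the output of Lemma 9 on $q_{\sigma_i}$ and $\tau_i$. Test whether
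$$f(z_1,\dots,z_n)\equiv0\pmod{p^M},$$
and accept if some tuple passes.

The tuples have polynomial length, and each test runs in polynomial space. An accepted tuple gives a solution of the congruences. Conversely, if a solution exists, Theorem 3 and Lemma 9 show that some tuple is accepted.

For question 1, choose an integer $M$ larger than the bound on $\log_2\Delta$ in Theorem 2. It has polynomially many bits and exceeds $v(\Delta)$. The system is solvable in $\mathbb Z_p$ if and only if it is solvable modulo $p^M$, which is question 3.

For question 2, a nonzero solution of a homogeneous system over $\mathbb Q_p$ can be scaled to lie in $\mathbb Z_p^n$ with some coordinate equal to $1$. So it suffices to ask question 1 once for each coordinate. ∎
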